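\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\pt}{\partial}
\newcommand{\dd}{{\rm\,d}}
\newcommand{\ul}{\mathrm{ul}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Bringing Navier--Stokes flows to rest by external forcing:\\ the sharp condition on the support of the force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the measurable sets $E\subset\R^n$, $n\ge2$, from which every Navier--Stokes flow can be stopped. They are exactly the thick sets, those which occupy a fixed proportion of every cube of some fixed size. If $E$ is thick, a bounded force supported in $E$ brings a flow of any size to rest, or onto any prescribed unforced flow, in an arbitrarily short time and without blow-up. If $E$ is not thick, then for generic smooth data no time-integrable force supported in $E$ can achieve a prescribed rate of energy decay, however slow. The set $E$ may be closed and nowhere dense, so that it carries no continuous force. The main step shows that rough forces on such a set can nevertheless translate the entire flow, almost rigidly and almost instantly.
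\end{abstract}

\section{Introduction}

The motion of a viscous incompressible fluid filling $\R^n$, $n\ge2$, is governed by
\begin{equation*}\tag{N-S}
\left\{
\begin{aligned}
&\pt_t u-\Delta u+u\cdot\nabla u+\nabla\pi=f,\\
&\Div u=0,\\
&u(\cdot,0)=a,
\end{aligned}\right.
\end{equation*}
with velocity $u$, pressure $\pi$, initial datum $a$ and external force $f$. We ask how much a force acting on only a part of the fluid can speed up the decay of the flow.

Without forcing, the energy of a well localised flow satisfies $\|u(t)\|_2^2=O(t^{-(n+2)/2})$, and this rate is generically optimal; see Wiegner \cite{W} and Miyakawa and Schonbek \cite{MS}. Brandolese and Okabe \cite{BO1,BO2} showed that, for small localised data with vanishing first moments, a force with compact support in space-time improves $O$ to $o$. Brandolese and Pageard \cite{BP} recently obtained arbitrary algebraic rates, for small data with enough vanishing moments, by forcing in a small box for all times.

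The strongest conclusion of this kind is that the flow stops in finite time. It is observed in \cite{BO1} that this is trivial when the force may act everywhere. On the other hand, a compactly supported force is in general not enough (see Remark~\ref{rem:compact}). The purpose of this paper is to find where the dividing line lies, with no restriction on the size of the data.

For the heat equation the answer is known. A measurable set $E\subset\R^n$ is called \emph{thick} if there are $\gamma,L>0$ such that
\begin{equation}\label{thick}
|E\cap Q|\ge\gamma|Q|\qquad\text{for every cube } Q=x+[0,L)^n .
\end{equation}
Egidi and Veseli\'c \cite{EV} and Wang, Wang, Zhang and Zhang \cite{WWZZ} proved that the heat equation on $\R^n$ is null controllable from $E$ if and only if $E$ is thick. For controls on measurable subsets of bounded domains, see \cite{AEWZ} for the heat equation and \cite{CSZ} for the Stokes system. Such linear results give access to (N-S) only for small data.

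Large data and short times are usually treated by Coron's return method \cite{C}: one superimposes a very fast flow, irrotational outside the control region, which carries the fluid through that region. This gives global controllability on closed surfaces and on tori (Coron and Fursikov \cite{CF}, Fursikov and Imanuvilov \cite{FI}) and in bounded domains with Navier conditions (Coron, Marbach and Sueur \cite{CMS}). For further recent progress, including no-slip walls, see the preprints \cite{P1,P2}. To our knowledge, the global results with a localised interior force all use an \emph{open} control region, and no necessary and sufficient condition was known for (N-S) in the whole space.

We prove that thickness is necessary and sufficient for (N-S), in every dimension, for data of any size and in any time. No interior point is required. For instance, $E$ can be $K+\Z^n$, where $K$ is a product of Cantor sets of arbitrarily small positive measure.

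For such a set the return method meets two obstacles. The first is that a smooth field which is irrotational outside $E$ is irrotational everywhere. The fast flow must therefore be rough. The natural candidates are $\alpha(t)\PP g$, where $g$ is bounded and supported in $E$ and $\PP$ is the Leray projector. But their viscous and inertial terms are distributions of positive order, which cannot serve as forces. We show that, if $g$ is carried by a compact set on which $E$ has a uniform lower density, both terms can be replaced by bounded functions supported in $E$, with errors that are small in subcritical norms.

The second obstacle is that a fast rough flow may amplify vorticity enormously. If it produces a displacement of order one in time $\theta$, the available stability bounds are exponential in a power of $1/\theta$, and the usual expansion in $\theta$ is lost. We use instead the room available at infinity. We spread $g=g_R$ over a region of size $R$ at distance $R$, in such a way that
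\begin{equation}\label{intro:pump}
\PP g_R\ \text{ is bounded in } L^{2n}_{\rm uloc}(\R^n),\qquad
\PP g_R\to\xi\ \text{ in } L^{2n}_{\rm loc}(\R^n)\quad(R\to\infty),
\end{equation}
where $\xi$ is any prescribed constant vector. The stability constant is then huge but \emph{independent of $R$}, while the original flow is negligible in the rough region when $R$ is large. Letting $R\to\infty$ with $\theta$ fixed, we find that the whole flow can be translated by $\xi$. Translating, forcing on $E$ and translating back amounts to forcing on any translate of $E$. (Uniform translations have been used on the torus, with open control regions, by Nersesyan and Rissel \cite{NR}.)

These two arguments are the new part of the paper. They bring the flow as close as we wish to any target. The remaining error is removed by a local argument which adapts known tools: propagation of smallness for analytic functions, as in \cite{AEWZ,WZ}, and an iteration on shrinking time intervals in the manner of Lebeau and Robbiano \cite{LR}.

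The results are stated in Section~2, and Section~3 collects the basic estimates. Section~4 contains the proofs. Subsections~\ref{sub:rough}--\ref{sub:trans} carry out the global construction, Subsection~\ref{sub:local} the local one, and Subsection~\ref{sub:end} concludes.

\section{The main result}

Let $L^2_\sigma$ be the space of divergence-free fields in $L^2(\R^n)$. A force on $(0,T)$ is called \emph{$E$-admissible} if it belongs to $L^\infty(0,T;L^2\cap L^\infty)$ and vanishes a.e.\ outside $E\times(0,T)$. For such a force and for $a\in L^2_\sigma\cap L^n$, a \emph{solution} of (N-S) on $[0,T]$ means a mild solution in Kato's class \cite{K}:
\[
u\in C\bigl([0,T];L^2_\sigma\cap L^n\bigr)\cap C\bigl((0,T];L^{2n}\bigr),\qquad
\lim_{t\to0}t^{1/4}\|u(t)\|_{2n}=0 .
\]
It is unique, and it exists at least for a short time. A \emph{weak solution} means any bounded, weakly continuous $u\colon[0,\infty)\to L^2_\sigma$ that satisfies (N-S) against divergence-free test fields. No energy inequality is required.

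\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $E\subset\R^n$ be measurable.
\begin{itemize}
\item[(i)] Assume that $E$ is thick. Let $T>0$, let $a\in L^2_\sigma\cap L^n$, and let $\bar u$ be any unforced solution on $[0,T]$. Then there is an $E$-admissible force $f$ such that the solution of (N-S) exists on $[0,T]$ and
\[
u(T)=\bar u(T).
\]
In particular, taking $\bar u=0$, the flow can be brought to rest at time $T$. Moreover, for any $\varepsilon>0$ one can take $f=f'+f''$, where $f'$ has compact support and $\sup_t\|f''(t)\|_{L^2\cap L^\infty}\le\varepsilon$.

\item[(ii)] Assume that $E$ is not thick. Let $s\ge0$, and let $\omega(t)>0$ tend to $0$ as $t\to\infty$. There is a dense $G_\delta$ set of data $a\in L^2_\sigma\cap H^s$ with the following property. For every $f\in L^1(0,\infty;L^2)$ vanishing outside $E\times(0,\infty)$, every weak solution of (N-S) satisfies
\[
\limsup_{t\to\infty}\frac{\|u(t)\|_2}{\omega(t)}=\infty .
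\]
In particular, none of these data can be brought to rest in finite time.
\end{itemize}
\end{theorem}

The core of the proof is the next statement. It uses only compactly supported forces, and it needs thickness only within a cone, which can be arbitrarily narrow.

\begin{theorem}\label{thm:approx}
Let $\Gamma$ be a nonempty open cone with vertex $0$, and assume that \eqref{thick} holds for the cubes contained in $\Gamma$. Let $a,b\in L^2_\sigma\cap L^{2n}$ and $\varepsilon>0$. Then there are $\theta\in(0,\varepsilon)$ and a compactly supported $E$-admissible force such that the solution of (N-S) exists on $[0,\theta]$ and
\[
\|u(\theta)-b\|_2+\|u(\theta)-b\|_{2n}<\varepsilon .
\]
\end{theorem}

\begin{remark}
For $n=2$, assertion (i) covers all data of finite energy. For $n=3$ and $a$ merely in $L^2_\sigma$, an unforced Leray solution belongs to $H^1\subset L^3$ at almost every time. Applying (i) from such a time, we obtain a Leray--Hopf solution with $u(T)=\bar u(T)$.
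\end{remark}

\begin{remark}\label{rem:compact}
The small term $f''$ cannot be dropped, even for Schwartz data. If $f$ is supported in a ball and $u(T)=0$, the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, applied to the vorticity outside that ball, shows that the vorticity of $a$ has compact support.
\end{remark}

\begin{remark}
The data in (ii) are smooth and can be arbitrarily small, but they need not have finite moments. We do not determine the optimal sets for classes of data with prescribed spatial decay. Nor do we estimate the size of $f'$, which is obtained from the Hahn--Banach theorem.
\end{remark}

\section{Notations and preliminary estimates}

By the scaling of (N-S) we may assume that $L=1$ in \eqref{thick}. We set $Q_k=k+[0,1)^n$ for $k\in\Z^n$, and
\[
p=2n,\qquad Y=L^2\cap L^p,\qquad X=L^2_\sigma\cap L^p,\qquad
\|V\|_{\ul}=\sup_k\|V\|_{L^p(Q_k)} .
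\]
Both $X$ and $Y$ carry the norm $\|\cdot\|_Y=\|\cdot\|_2+\|\cdot\|_p$, and $Y$ is used for vectors and tensors alike. We write $A\lesssim B$ when $A\le cB$ with $c$ depending only on $n$. We denote by $\FF$ the space of bounded, compactly supported vector fields that vanish a.e.\ outside $E$.

The integral form of (N-S) is
\begin{equation}\label{mild}
u(t)=e^{t\Delta}a+\int_0^te^{(t-s)\Delta}\PP f(s)\dd s+G(u,u)(t),
\end{equation}
where
\[
G(V,v)(t)=-\int_0^te^{(t-s)\Delta}\PP\,\Div(V\otimes v)(s)\dd s .
\]
We also put $B(V,v)=G(V,v)+G(v,V)$. The kernel $F(\cdot,t)$ of $e^{t\Delta}\PP\,\Div$ satisfies $|F(x,t)|\lesssim(|x|+\sqrt t)^{-n-1}$; see \cite{Lem}. In particular, this operator has norm $\lesssim t^{-1/2}$ on $Y$.

\begin{lemma}\label{lem:bil}
For $0<t\le1$ and $r\in\{2,p\}$,
\[
\|F(t)*(V\otimes v)\|_r+\|F(t)*(v\otimes V)\|_r\lesssim t^{-3/4}\|V\|_{\ul}\|v\|_r .
\]
\end{lemma}

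\begin{proof}
Since $1/p+1/r\le1$, the inequalities of Young and H\"older give
\[
\|F(t)*(V\otimes v)\|_{L^r(Q_k)}\lesssim\|V\|_{\ul}\sum_l\|F(t)\|_{L^{p'}(Q_k-Q_l)}\|v\|_{L^r(Q_l)} .
\]
By the pointwise bound, $\sum_l\|F(t)\|_{L^{p'}(Q_0-Q_l)}\lesssim t^{-1/2-n/(2p)}+1\lesssim t^{-3/4}$. We conclude by Young's inequality on $\Z^n$. The second term is treated in the same way.
\end{proof}

The next lemma turns approximate solutions into exact ones. What matters is that its constant depends only on the \emph{uniformly local} size of the approximate solution.

\begin{lemma}\label{lem:stab}
For every $M>0$ there is $C_M\ge1$ with the following property. Let $0<\tau\le1$, $a\in X$, $f\in L^\infty(0,\tau;Y)$, and $w\in C([0,\tau];X)$ with $\sup_t\|w\|_{\ul}\le M$. Assume that the defect
\[
D=e^{t\Delta}a+\int_0^te^{(t-s)\Delta}\PP f\dd s+G(w,w)-w
\]
satisfies $d:=\sup_t\|D\|_Y\le1/C_M$. Then \eqref{mild} has a solution $u\in C([0,\tau];X)$, and $\sup_t\|u-w\|_Y\le C_Md$.
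\end{lemma}

\begin{proof}
The difference $y=u-w$ must solve $y=D+B(w,y)+G(y,y)$. Let $\lambda\ge1$ and $C_M=2e^\lambda$. Consider the ball of radius $2d$ in $C([0,\tau];X)$ for the norm $\sup_te^{-\lambda t}\|y(t)\|_Y$. Its elements satisfy $\|y(t)\|_{\ul}\le1$. By Lemma~\ref{lem:bil}, the right-hand side has on this ball a Lipschitz constant
\[
\lesssim(M+1)\int_0^\infty e^{-\lambda s}s^{-3/4}\dd s\lesssim(M+1)\lambda^{-1/4}.
\]
We choose $\lambda=\lambda(M)$ so that this constant is at most $1/2$, and apply the contraction principle.
\end{proof}

\begin{lemma}\label{lem:kick}
Let $a\in X$ and $h\in Y$. For small $\theta>0$, the solution with force $f=h/\theta$ exists in $C([0,\theta];X)$, and $u(\theta)\to a+\PP h$ in $X$ as $\theta\to0$.
\end{lemma}

\begin{proof}
The field $w(t)=e^{t\Delta}a+\theta^{-1}\int_0^te^{s\Delta}\PP h\dd s$ is bounded in $X$ on $[0,\theta]$, uniformly in $\theta$, and $w(\theta)\to a+\PP h$. Its defect is $G(w,w)=O(\theta^{1/4})$, so Lemma~\ref{lem:stab} applies.
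\end{proof}

We shall use the following form of the propagation of smallness, due to Vessella \cite{V}; see also \cite[Theorem~4]{AEWZ}. Let $\varphi$ be real analytic in a ball $B_{2R}$, with $|\pt^\nu\varphi|\le A\,|\nu|!\,\sigma^{-|\nu|}$ there for all multi-indices $\nu$, where $0<\sigma\le R$. Let $E_0$ be a subset of positive measure of the concentric ball $B_R$. Then
\begin{equation}\label{vess}
\|\varphi\|_{L^\infty(B_R)}\le C\Bigl(\frac1{|E_0|}\int_{E_0}|\varphi|\Bigr)^{\kappa}A^{1-\kappa},
\end{equation}
where $C$ and $\kappa\in(0,1)$ depend only on $n$, $\sigma/R$ and $|E_0|/|B_R|$. This has a known global consequence (compare \cite{WZ}), whose short proof we include. We write $\Lambda=\sqrt{-\Delta}$.

\begin{lemma}\label{lem:interp}
Let $E$ be thick and $0<\rho\le1$. There are $C>0$ and $\kappa\in(0,1)$ such that
\[
\|\varphi\|_2\le C\|\varphi\|_{L^2(E)}^\kappa\|e^{\rho\Lambda}\varphi\|_2^{1-\kappa}
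\qquad\text{whenever } e^{\rho\Lambda}\varphi\in L^2 .
\]
\end{lemma}

\begin{proof}
Let $R=\sqrt n$, $\sigma=\rho/4$ and
\[
A_k^2=\sum_\nu\Bigl(\frac{\sigma^{|\nu|}}{|\nu|!}\Bigr)^2\|\pt^\nu\varphi\|^2_{L^\infty(B(k,2R))}.
\]
Plancherel's theorem gives $\|\pt^\nu\varphi\|_{H^n}\le C|\nu|!\,(2/\rho)^{|\nu|}\|e^{\rho\Lambda}\varphi\|_2$. By Sobolev's inequality and the bounded overlap of the balls, $\sum_kA_k^2\le C\|e^{\rho\Lambda}\varphi\|_2^2$. Applying \eqref{vess} with a subset of $E\cap Q_k$ of measure $\gamma$, we get
\[
\|\varphi\|_{L^2(Q_k)}^2\le C\|\varphi\|_{L^2(E\cap Q_k)}^{2\kappa}A_k^{2(1-\kappa)} .
\]
It remains to sum over $k$ with H\"older's inequality.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:approx}}

\subsection{Replacing singular forces by bounded ones}\label{sub:rough}

In this subsection $E$ is any measurable set. We call a compact set $K\subset E$ a \emph{core} of $E$ if there is $r_0>0$ such that
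\begin{equation}\label{core}
|E\cap B(x,r)|\ge\tfrac12|B(x,r)|\qquad(x\in K,\ 0<r\le r_0).
\end{equation}
A finite union of cores is a core. By Lebesgue's density theorem, almost every $x\in E$ satisfies the inequality in \eqref{core} with $r_0=1/j$ for some integer $j$. Hence, by inner regularity, $E\cap Q_k$ contains a core of measure at least $\frac12|E\cap Q_k|$.

Recall that the gradient of a $W^{1,1}_{\rm loc}$ function vanishes a.e.\ on the zero set of the function. The first part of the next lemma will take care of the viscous term, and the second part of the inertial term.

\begin{lemma}\label{lem:approx}
Let $g$ be a bounded vector field vanishing outside a core $K$. Let $V=\PP g$ and $\eta>0$.
\begin{itemize}
\item[(a)] There are $f_1\in\FF$ and $W\in X\cap H^2$ such that
\[
(1-\Delta)W=\PP f_1,\qquad\|W-V\|_2+\|W-V\|_{2p}\le\eta .
\]
\item[(b)] There are $f_2\in\FF$, a vector field $h\in Y$ and a tensor $S_0\in Y$ such that
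\[
\PP\,\Div(V\otimes V)=\PP(f_2+h+\Div S_0),\qquad\|h\|_Y+\|S_0\|_Y\le\eta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We take $W=\PP(1-\Delta)^{-1}f_1$. As $\PP$ is bounded on $L^2\cap L^{2p}$, it suffices to show that $g$ lies in the closure of $(1-\Delta)^{-1}\FF$ in this space. Let $\zeta\in L^2+L^{(2p)'}$ annihilate $(1-\Delta)^{-1}\FF$. Then $\psi=(1-\Delta)^{-1}\zeta$ belongs to $W^{2,1}_{\rm loc}$ and vanishes a.e.\ on $E$. So do its first derivatives, and therefore its second derivatives. Hence $\zeta=\psi-\Delta\psi=0$ a.e.\ on $E$, and $\int\zeta\cdot g=0$. The Hahn--Banach theorem gives the claim.

(b) Since $V\in L^q$ for all $1<q<\infty$, the symmetric tensor
\[
S=V\otimes V-\tfrac12|V|^2I
\]
belongs to $Y$, and $\PP\,\Div S=\PP\,\Div(V\otimes V)$. Outside $K$ the field $V$ is both irrotational and divergence-free, hence smooth. Thus
\begin{equation}\label{divS}
\Div S=V\cdot\nabla V-\tfrac12\nabla|V|^2=0\qquad\text{in }\R^n\setminus K .
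\end{equation}
Let $N$ be the space of pairs $(h',S')\in Y\times Y$ such that $h'+\Div S'=0$. It suffices to prove that $(0,S)$ lies in the closure of $(\FF\times\{0\})+N$ in $Y\times Y$. Indeed, we can then write $(0,S)$ as an element of this space plus a small pair $(h,S_0)$, and apply the map $(h',S')\mapsto h'+\Div S'$.

Let $\ell$ be a continuous linear form that vanishes on $(\FF\times\{0\})+N$. We have
\[
\ell(h',S')=\int\psi\cdot h'+\int\Psi:S',\qquad\psi,\Psi\in L^2+L^{p'}\subset L^{p'}_{\rm loc}.
\]
Testing on $\FF\times\{0\}$ shows that $\psi=0$ a.e.\ on $E$. Testing on $(-\Div S',S')$ with $S'\in C_c^\infty$ shows that $\nabla\psi=-\Psi$. Consequently $\Psi=0$ a.e.\ on $K$.

Let $K_\sigma$ be the $\sigma$-neighbourhood of $K$, where $2\sigma\le r_0$. If $\{x_i\}$ is a maximal $\sigma$-separated subset of $K$, the balls $B(x_i,2\sigma)$ cover $K_\sigma$ with bounded overlap. By \eqref{core}, $\psi$ vanishes on at least half of each ball. Poincar\'e's inequality on these balls gives
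\begin{equation}\label{poinc}
\|\psi\|_{L^{p'}(K_\sigma)}\lesssim\sigma\|\Psi\|_{L^{p'}(K_{2\sigma})} .
\end{equation}
Choose $\chi\in C_c^\infty(K_\sigma)$ with $0\le\chi\le1$, $\chi=1$ near $K$, and $|\nabla\chi|\lesssim1/\sigma$. By \eqref{divS}, the pair $(S\nabla\chi,(1-\chi)S)$ belongs to $N$. Using \eqref{poinc}, we obtain
\[
|\ell(0,S)|=|\ell(-S\nabla\chi,\chi S)|\lesssim\|S\|_p\|\Psi\|_{L^{p'}(K_{2\sigma})} .
\]
Since $K$ is compact, the last norm tends to $\|\Psi\|_{L^{p'}(K)}=0$ as $\sigma\to0$. Hence $\ell(0,S)=0$, and we conclude again by the Hahn--Banach theorem.
\end{proof}

\subsection{A uniform stream generated from far away}

In this subsection and the next one, $E$ satisfies the assumption of Theorem~\ref{thm:approx}. We now establish \eqref{intro:pump}.

\begin{lemma}\label{lem:pump}
Let $\xi\in\R^n$. For large $R$ there are bounded fields $g_R$, each vanishing outside some core of $E$, such that $V_R=\PP g_R$ satisfies
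\[
\sup_R\|V_R\|_{\ul}<\infty,\qquad V_R\to\xi\ \text{ in }L^p_{\rm loc}\quad(R\to\infty).
\]
\end{lemma}

\begin{proof}
Away from the origin, the convolution kernel of $\PP$ is the invertible matrix
\[
\mathcal K(x)=c_n|x|^{-n}\bigl(n|x|^{-2}\,x\otimes x-I\bigr),\qquad c_n\ne0 .
\]
If $\chi\in C_c^\infty(\Gamma\setminus\{0\})$ is nonnegative, has integral one and has sufficiently small support near a given point, then $\int\mathcal K\chi$ is invertible too. The field $H=\chi\,(\int\mathcal K\chi)^{-1}\xi$ then satisfies $\PP H(0)=\xi$. Moreover, $\PP H$ is bounded and continuous, since its Fourier transform is integrable. Put $H_R=H(\cdot/R)$. Then $\PP H_R=(\PP H)(\cdot/R)$ is uniformly bounded and tends to $\xi$ locally uniformly.

Let $J_R$ be the finite set of those $k$ for which $Q_k$ meets the support of $H_R$. For large $R$ these cubes lie in $\Gamma$, and $|k|\ge cR$ for some $c>0$. For each $k\in J_R$ choose a core $K^k\subset E\cap Q_k$ with $|K^k|\ge\gamma/2$, and define
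\[
g_R=\sum_{k\in J_R}\frac{\mathbf 1_{K^k}}{|K^k|}\int_{Q_k}H_R .
\]
Then $g_R-H_R=\sum_{k\in J_R}b_k$, where $b_k$ vanishes outside $Q_k$, has mean zero, and satisfies $|b_k|\le(1+2/\gamma)\|H\|_\infty$. We use the $L^p$-boundedness of $\PP$ when $|k-l|\le4\sqrt n$. Otherwise we use the zero mean of $b_k$ and the bound $|\nabla\mathcal K(x)|\lesssim|x|^{-n-1}$. This gives
\[
\|\PP b_k\|_{L^p(Q_l)}\le C(1+|k-l|)^{-n-1},
\]
with $C$ independent of $k$, $l$ and $R$. The sum over $k\in J_R$ is bounded uniformly in $l$ and $R$, and for fixed $l$ it is $O(1/R)$.
\end{proof}

\subsection{Translating the flow}\label{sub:trans}

\begin{proposition}\label{prop:trans}
The conclusion of Theorem~\ref{thm:approx} holds when $b=a(\cdot-\xi)$, for any $\xi\in\R^n$.
\end{proposition}

\begin{proof}
We shall choose three parameters $\theta$, $R$ and $\eta$, in this order.

\smallskip
\emph{The translated flow.}
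By Lemma~\ref{lem:kick} with $h=0$, we can fix $\theta<\min\{\varepsilon,1\}$ such that the unforced solution $v$ with datum $a$ belongs to $C([0,\theta];X)$ and $\|v(\theta)-a\|_Y<\varepsilon/2$. Fix $\alpha\in C_c^\infty(0,\theta)$ with integral one, and set
\[
z(x,t)=v\Bigl(x-\xi\int_0^t\alpha(s)\dd s,\ t\Bigr).
\]
Then $z\in C([0,\theta];X)$ and $\|z(\theta)-b\|_Y<\varepsilon/2$. This field solves
\[
\pt_tz-\Delta z+\PP\,\Div(z\otimes z)+\alpha\,\xi\cdot\nabla z=0 .
\]
As $\xi\cdot\nabla z=\PP\,\Div(\xi\otimes z+z\otimes\xi)$, we have
\begin{equation}\label{eq:z}
z=e^{t\Delta}a+G(z,z)+B(\alpha\xi,z).
\end{equation}

\emph{The approximate solution.}
Take $g=g_R$ and $V=V_R$ from Lemma~\ref{lem:pump}. For $0<\eta\le1$, take $W,f_1,f_2,h,S_0$ from Lemma~\ref{lem:approx}. We define
\begin{equation}\label{ansatz}
w=z+\alpha W,\qquad f=(\alpha'-\alpha)g+\alpha f_1+\alpha^2f_2 .
\end{equation}
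The force $f$ is $E$-admissible and compactly supported, and $w(\theta)=z(\theta)$. By interpolation, $\|W-V\|_q\le\eta$ for $2\le q\le2p$. Therefore
\[
\sup_t\|w\|_{\ul}\le M:=\sup_t\|v\|_Y+\|\alpha\|_\infty\Bigl(1+\sup_R\|V_R\|_{\ul}\Bigr),
\]
and \emph{$M$ depends neither on $R$ nor on $\eta$}.

Let us compute the defect of $w$. Since $-\Delta W=\PP f_1-W$ and $\alpha(0)=0$,
\[
\alpha(t)W=\int_0^te^{(t-s)\Delta}\bigl[(\alpha'-\alpha)W+\alpha\,\PP f_1\bigr]\dd s .
\]
By Lemma~\ref{lem:approx}(b), with $S_1=S_0+W\otimes W-V\otimes V$,
\[
G(\alpha W,\alpha W)=-\int_0^te^{(t-s)\Delta}\alpha^2\,\PP(f_2+h+\Div S_1)\dd s .
\]
Combining these identities with \eqref{eq:z} and \eqref{ansatz}, we find that the terms containing $f_1$ and $f_2$ cancel. What remains is $D=D_1+D_2$, where
\begin{align*}
D_1&=B\bigl(\alpha(V-\xi),z\bigr),\\
D_2&=B\bigl(\alpha(W-V),z\bigr)
-\int_0^te^{(t-s)\Delta}\bigl[(\alpha'-\alpha)(W-V)+\alpha^2\,\PP(h+\Div S_1)\bigr]\dd s .
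\end{align*}

\emph{The choice of $R$ and $\eta$.}
Let $d_0=\min\{1,\varepsilon/2\}/C_M$. We split the products in $D_1$ between the regions $|x|\le A$ and $|x|>A$. Lemma~\ref{lem:bil} gives
\[
\sup_t\|D_1\|_Y\lesssim\|\alpha\|_\infty\Bigl(\|V_R-\xi\|_{L^p(|x|\le A)}\sup_t\|z\|_Y
+\|V_R-\xi\|_{\ul}\sup_t\|\mathbf 1_{|x|>A}\,z\|_Y\Bigr).
\]
The set $z([0,\theta])$ is compact in $Y$, so the second term tends to $0$ as $A\to\infty$, uniformly in $R$. For fixed $A$, the first term tends to $0$ as $R\to\infty$. We can thus fix $R$ such that $\sup_t\|D_1\|_Y\le d_0/2$.

Now $V$ is fixed, and H\"older's inequality gives $\|S_1\|_Y\lesssim\eta\,(1+\|V\|_4+\|V\|_{2p})$. Hence $\sup_t\|D_2\|_Y=O(\eta)$, and we fix $\eta$ so that this is at most $d_0/2$.

By Lemma~\ref{lem:stab}, the solution with force $f$ exists on $[0,\theta]$, and $\|u(\theta)-z(\theta)\|_Y\le\varepsilon/2$. This proves the proposition.
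\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Call an isometry $\Phi$ of $X$ \emph{realisable} if the conclusion of the theorem holds with $b=\Phi(a)$, for all $a\in X$ and $\varepsilon>0$. A composition of realisable isometries is realisable: we apply the forces one after the other, and both the times and the errors add up.

Translations are realisable by Proposition~\ref{prop:trans}. The maps $a\mapsto a+\PP h$ with $h\in\FF$ are realisable by Lemma~\ref{lem:kick}. Conjugating the latter by translations and composing, we see that $a\mapsto a+\PP h$ is realisable whenever $h$ is a finite sum of translates of elements of $\FF$.

These sums are dense in $Y$. Indeed, a function in $L^2+L^{p'}$ that annihilates them vanishes a.e.\ on every translate of $E$. Since $|E|>0$, it vanishes a.e.\ by Fubini's theorem. So $\PP h$ can be made arbitrarily close to $b-a$ in $X$.
\end{proof}

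\subsection{Removing a small error}\label{sub:local}

Let now $E$ be thick, let $T\le1$, and let $\bar u$ be an unforced solution on $[0,T]$. In this subsection, constants may depend on $E$, $T$ and $\bar u$. For positive times $\bar u$ is analytic in space (see \cite{FT,Lem}): there is $\rho\in(0,1]$ such that
\begin{equation}\label{analytic}
\sup_{T/2\le t\le T}\int_{\R^n}e^{\rho|\zeta|}\,|\widehat{\bar u}(\zeta,t)|\dd\zeta<\infty .
\end{equation}
To obtain this form of the statement, note that $\bar u$ is bounded in $H^n$ on $[T/4,T]$, so that $\widehat{\bar u}$ is bounded in $L^1$. Starting from any $t_0$ in this interval, Picard's iteration then converges in the norm $\sup_t\int e^{\sqrt{t-t_0}\,|\zeta|}|\widehat u(\zeta,t)|\dd\zeta$, for a time independent of $t_0$.

On subintervals of $[T/2,T]$ we consider the linearised equation and its adjoint, for divergence-free $z$ and $\varphi$:
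\begin{align}
\pt_tz-\Delta z+\PP\,\Div(\bar u\otimes z+z\otimes\bar u)&=\PP f,\label{lin}\\
-\pt_t\varphi-\Delta\varphi-\PP\bigl((\nabla\varphi+\nabla\varphi^{\mathsf T})\bar u\bigr)&=0 .\label{adj}
\end{align}
Both are well posed in $L^2_\sigma$, the second one backward in time. By Lemma~\ref{lem:bil} and the weighted norm used for Lemma~\ref{lem:stab}, equation \eqref{lin} is also well posed in $X$, with
\begin{equation}\label{linX}
\sup_t\|z\|_Y\le C\bigl(\|z(t_0)\|_Y+\sup_t\|f\|_Y\bigr),
\end{equation}
where $t_0$ is the initial time.

\begin{lemma}\label{lem:gevrey}
Let $y_1$ be obtained from $y_0\in L^2_\sigma$ by solving, during a time $\sigma$, either \eqref{lin} with $f=0$, or \eqref{adj} backward. Then
\[
\|y_1\|_2\le C\|y_0\|_2,\qquad
\|e^{\rho\Lambda}y_1\|_2+\|y_1\|_\infty\le e^{C/\sigma}\|y_0\|_2 .
\]
\end{lemma}

\begin{proof}
Let $s\in[0,\sigma]$ be the elapsed time and $y(s)$ the solution. For $A>0$, put $\tilde y=\exp\bigl(\rho s\sigma^{-1}\min\{\Lambda,A\}\bigr)y$. The Fourier weight is submultiplicative and is at most $e^{\rho|\zeta|}$. By \eqref{analytic} and Young's inequality for convolutions,
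\[
\frac12\frac{\rm d}{{\rm d}s}\|\tilde y\|_2^2+\|\nabla\tilde y\|_2^2
\le\Bigl(\frac\rho\sigma+C\Bigr)\|\tilde y\|_2\|\nabla\tilde y\|_2 .
\]
Hence $\|\tilde y(\sigma)\|_2\le e^{C/\sigma}\|y_0\|_2$. We let $A\to\infty$ and use Sobolev's embedding. The first bound follows from the same computation without the weight.
\end{proof}

The force in the next lemma comes from the classical penalised duality method of control theory.

\begin{lemma}\label{lem:step}
There is $m\ge1$ with the following property. Let $[t_0,t_0+\tau]\subset[T/2,T]$, $0<\epsilon\le e^{-m/\tau}$ and $b\in X$. Then there is an $E$-admissible force $f$ such that the solution of \eqref{lin} with $z(t_0)=b$ satisfies
\[
\|z(t_0+\tau)\|_Y\le\epsilon\|b\|_Y,\qquad
\sup_t\|z\|_Y+\sup_t\|f\|_{L^2\cap L^\infty}\le\epsilon^{-m}\|b\|_Y .
\]
\end{lemma}

\begin{proof}
We shift time so that $t_0=0$, and write $\tau=3\sigma$. For $\psi\in L^2_\sigma$, let $\varphi_\psi$ solve \eqref{adj} on $[0,2\sigma]$ with $\varphi_\psi(2\sigma)=\psi$. Let $\mathcal G\psi$ be the value at time $2\sigma$ of the solution of \eqref{lin} with zero datum and force $\mathbf 1_{E\times(0,\sigma)}\varphi_\psi$. By duality,
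\[
\langle\mathcal G\psi,\psi'\rangle=\int_0^\sigma\!\!\int_E\varphi_\psi\cdot\varphi_{\psi'}\dd x\dd t ,
\]
so $\mathcal G$ is bounded, symmetric and nonnegative on $L^2_\sigma$.

Let $z^0$ solve \eqref{lin} with datum $b$ and no force. For $\mu>0$ we define
\[
\psi=(I+\mu\mathcal G)^{-1}z^0(2\sigma),\qquad\varphi=\varphi_\psi,\qquad
f=-\mu\,\mathbf 1_{E\times(0,\sigma)}\,\varphi .
\]
Then $z(2\sigma)=z^0(2\sigma)-\mu\mathcal G\psi=\psi$, and
\begin{equation}\label{J}
J^2:=\|\psi\|_2^2+\mu\int_0^\sigma\|\varphi\|_{L^2(E)}^2\dd t
=\langle z^0(2\sigma),\psi\rangle=\langle b,\varphi(0)\rangle .
\end{equation}
There is $t\in[0,\sigma]$ such that $\|\varphi(t)\|_{L^2(E)}\le(\mu\sigma)^{-1/2}J$. By Lemmas~\ref{lem:interp} and~\ref{lem:gevrey},
\[
\|\varphi(0)\|_2\le C\|\varphi(t)\|_2
\le e^{C/\tau}\|\varphi(t)\|_{L^2(E)}^\kappa\|\psi\|_2^{1-\kappa}
\le e^{C/\tau}\mu^{-\kappa/2}J .
\]
Here $C$ changes from one term to the next. Inserting this in \eqref{J}, we get
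\[
\|\psi\|_2\le J\le e^{C/\tau}\mu^{-\kappa/2}\|b\|_2 .
\]
We take $\mu=\epsilon^{-4/\kappa}$ and apply Lemma~\ref{lem:gevrey} once more, to $z$ on $[2\sigma,3\sigma]$ and to $\varphi$. This gives
\[
\|z(\tau)\|_Y\le e^{C/\tau}\epsilon^2\|b\|_2,\qquad
\sup_t\|f\|_{L^2\cap L^\infty}\le e^{C/\tau}\epsilon^{2-4/\kappa}\|b\|_2 .
\]
Together with \eqref{linX}, this proves the lemma if $m$ is large enough.
\end{proof}

\begin{proposition}\label{prop:local}
There is $c>0$ such that the following holds for all small $\tau>0$, with $\delta=e^{-c/\tau}$. If $u(T-\tau)\in X$ and $\|u(T-\tau)-\bar u(T-\tau)\|_Y\le\delta$, there is an $E$-admissible force on $(T-\tau,T)$, with $\sup_t\|f\|_{L^2\cap L^\infty}\le\delta^{3/4}$, for which the solution exists up to time $T$ and $u(T)=\bar u(T)$.
\end{proposition}

\begin{proof}
Let $c=4m^2(8m+1)$, and define
\[
\delta_0=\delta,\qquad\delta_{j+1}=\delta_j^{1+1/(8m)},\qquad
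\tau_j=\frac{4m^2}{\log(1/\delta_j)} .
\]
Then $\sum_j\tau_j=\tau$. So the times $t_0=T-\tau$, $t_{j+1}=t_j+\tau_j$ increase to $T$.

Assume that $u$ has been constructed up to $t_j$, and that $b=u(t_j)-\bar u(t_j)$ satisfies $\|b\|_Y\le\delta_j$. We apply Lemma~\ref{lem:step} on $[t_j,t_{j+1}]$ with $\epsilon=e^{-m/\tau_j}=\delta_j^{1/(4m)}$. We obtain $f$ and $z$ such that
\[
\sup_t\|z\|_Y+\sup_t\|f\|_{L^2\cap L^\infty}\le\delta_j^{3/4},\qquad
\|z(t_{j+1})\|_Y\le\delta_j^{1+1/(4m)} .
\]
On this interval the defect of $w=\bar u+z$ is $G(z,z)$, whose norm is $\lesssim\delta_j^{3/2}$. We use Lemma~\ref{lem:stab} with $M=1+\sup_{[T/2,T]}\|\bar u\|_Y$. If $\delta$ is small, independently of $j$, the solution with force $f$ extends to $t_{j+1}$ and satisfies
\[
\sup_{[t_j,t_{j+1}]}\|u-\bar u\|_Y\le2\delta_j^{3/4},\qquad
\|(u-\bar u)(t_{j+1})\|_Y\le\delta_j^{1+1/(4m)}+C\delta_j^{3/2}\le\delta_{j+1}.
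\]
By induction, $u$ and $f$ are defined on $[T-\tau,T)$, and $u(t)\to\bar u(T)$ in $X$ as $t\to T$. Since $f$ is bounded in $Y$, the integral equation holds up to time $T$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:main}}\label{sub:end}

\paragraph{Thick sets.}
We may assume that $T\le1$, because the force can be switched off once $u$ has reached $\bar u$. Fix $\tau<T/2$ as in Proposition~\ref{prop:local}, so small that $\delta^{3/4}\le\varepsilon$.

We first let the flow evolve freely up to a small time $t_*\in(0,T/4)$, so that $u(t_*)\in X$. Let $M=1+\sup_{[t_*,T]}\|\bar u\|_Y$. Next we apply Theorem~\ref{thm:approx} with the target $\bar u(t_*)$. As $\bar u$ is continuous in $X$ at $t_*$, we obtain a time $t_1\in(t_*,T/2)$ and a compactly supported force $f'$ on $(t_*,t_1)$ such that
\[
\|u(t_1)-\bar u(t_1)\|_Y\le\delta/C_M .
\]
On $[t_1,T-\tau]$ we apply no force. There the defect of $w=\bar u$ is $e^{(t-t_1)\Delta}(u-\bar u)(t_1)$. By Lemma~\ref{lem:stab}, $u$ exists up to $T-\tau$ and stays within distance $\delta$ of $\bar u$. Finally, Proposition~\ref{prop:local} provides a force $f''$ on $(T-\tau,T)$ for which $u(T)=\bar u(T)$. This proves (i).

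\paragraph{Sets that are not thick.}
For every integer $j\ge1$ there is a cube $x_j+[0,j)^n$ in which $E$ has relative measure at most $j^{-2}$. Fix a divergence-free $\psi\in C_c^\infty((0,1)^n)$ with $\|\psi\|_2=1$, and put $\psi_j(x)=j^{-n/2}\psi((x-x_j)/j)$. Then
\[
\|\psi_j\|_2=1,\quad\|\psi_j\|_{H^s}\le C,\quad\|\psi_j\|_{L^2(E)}\le\frac Cj,\quad
\|\Delta\psi_j\|_2+\|\nabla\psi_j\|_\infty\le\frac C{j^2} .
\]
The linear forms $a\mapsto\langle a,\psi_j\rangle$ have norms at least $1/C$ on $L^2_\sigma\cap H^s$. By the Banach--Steinhaus theorem,
\begin{equation}\label{generic}
\limsup_{j\to\infty}\frac{|\langle a,\psi_j\rangle|}{\omega(j)+1/j}=\infty
\end{equation}
for all $a$ in a dense $G_\delta$ set.

Take such an $a$, a force $f$ as in (ii), and a weak solution $u$. Let $U=\sup_t\|u(t)\|_2$. Testing (N-S) against $\psi_j$ gives
\[
\langle u(j),\psi_j\rangle-\langle a,\psi_j\rangle
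=\int_0^j\!\!\int_{\R^n}\bigl(u\cdot\Delta\psi_j+(u\otimes u):\nabla\psi_j+f\cdot\psi_j\bigr)\dd x\dd t .
\]
Since $f$ vanishes outside $E$, it follows that
\[
|\langle a,\psi_j\rangle|\le\|u(j)\|_2+\frac Cj\bigl(U+U^2+\|f\|_{L^1(0,\infty;L^2)}\bigr).
\]
In view of \eqref{generic}, the sequence $\|u(j)\|_2/\omega(j)$ is unbounded. If the flow could be brought to rest in finite time, extending $u$ and $f$ by zero would contradict this. The proof of Theorem~\ref{thm:main} is complete.\qed

\end{document}
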